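\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{quest}[theorem]{Question}
\newcommand{\X}{\mathcal X}
\newcommand{\D}{\Delta}
\newcommand{\Ds}{\Delta^*}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\FC}{\mathcal C}
\newcommand{\En}{\operatorname{En}}
\newcommand{\Bim}{\operatorname{Bim}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\id}{\mathrm{id}}

\title[Nondeformability beyond the Moishezon case]{Nondeformability of compact complex manifolds beyond the Moishezon case}
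\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Global nondeformability, isotrivial family, Fujiki class, rational quotient, Kodaira dimension}
\subjclass[2020]{32G05, 32J27, 32H04, 14D15}

\begin{document}

\begin{abstract}
Consider a smooth family over a disk whose noncentral fibers are copies
of one manifold $S$ in Fujiki's class $\FC$. With no assumption on the
central fiber, we prove that the family is trivial unless $S$ is
bimeromorphic to the projective completion of an affine bundle. In
dimension at least two, every excluded bimeromorphic class contains a
counterexample. For arbitrary compact complex manifolds of dimension
$n$, the same rigidity holds when $\kappa(S)\ge n-1$. For $n\ge3$ it
fails in every Kodaira dimension from $0$ to $n-2$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a disk $\D\subset\C$ about $0$ and put $\Ds=\D\setminus\{0\}$. We
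study smooth families
\[
\pi:\X\longrightarrow\D,\qquad X_t=\pi^{-1}(t),
\]
that is, proper holomorphic submersions with connected fibers of
dimension $n\ge1$. A compact complex manifold $S$ is \emph{globally
nondeformable} if $X_0\simeq S$ in every smooth family with
$X_t\simeq S$ for all $t\ne0$. The following problem goes back to Siu.

\begin{quest}
Which compact complex manifolds are globally nondeformable?
\end{quest}

Projective spaces have this property by Siu \cite{Siu89}, and
hyperquadrics of dimension at least three by Hwang \cite{Hw}. Many
other results need a hypothesis on the central fiber. For K\"ahler
families, Hwang--Mok \cite{HM} studied rational homogeneous manifolds of
Picard number one, and Li--Liu \cite{LL} treated projective manifolds
with semiample canonical bundle. Assuming that all fibers are K\"ahler,
Li \cite{LiK} settled the non-uniruled case and Rao--Wang
\cite[Theorem~1.4]{RW} the non-ruled case. Rao--Wang
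\cite[Theorem~1.5]{RW} also obtain $X_0\simeq S$ when $X_0$ is known to
be a non-ruled manifold in Fujiki's class $\FC$. Our starting point is
the theorem of Li \cite[Theorem~1.2]{Li}, which assumes nothing about
$X_0$: a Moishezon manifold with $\kappa(S)\ge0$ is globally
nondeformable.

We extend that theorem to the class $\FC$ and replace $\kappa(S)\ge0$ by
the weakest possible bimeromorphic condition. Call $S$ \emph{affinely
ruled} if it is bimeromorphic to $\PP(E)$, where $E$ is a vector bundle
of rank at least two on a compact complex manifold $Z$ and there is a
surjection $\ell:E\to\OO_Z$. Then $\PP(E)$ is the projective completion
of the affine bundle $\{\ell=1\}$.

\begin{theorem}\label{thm:main}
Let $S$ be a compact complex manifold in the class $\FC$.
\begin{enumerate}
\item If $S$ is not affinely ruled, it is globally nondeformable.
Moreover, a smooth family with uncountably many fibers biholomorphic to
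$S$ is isomorphic to $S\times\D$ over $\D$.
\item If $S$ is affinely ruled and $\dim S\ge2$, some compact complex
manifold bimeromorphic to $S$ is not globally nondeformable.
\end{enumerate}
\end{theorem}

Part (1) applies to every non-ruled compact K\"ahler manifold, and to
every manifold in $\FC$ with $\kappa\ge0$. A Moishezon manifold is
affinely ruled exactly when it is bimeromorphic to a product
$Z\times\PP^1$. In general the condition is more restrictive than being
ruled.

\begin{example}
Let $Z$ be a K3 surface with trivial Picard group and let $S=\PP(T_Z)$.
Since $Z$ contains no curve, $S\to Z$ is the only ruling of $S$ up to
bimeromorphic equivalence. If $S$ were affinely ruled, this ruling would
have a meromorphic section. That section would give an invertible
subsheaf of $T_Z$, hence a nonzero vector field on $Z$. So the ruled
threefold $S$ and all its smooth models are globally nondeformable.
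\end{example}

A countable dense set of isomorphic fibers would not suffice in (1); see
\cite[Example~3.5]{RW}. We do not decide which individual affinely ruled
manifolds are nondeformable. This depends on the model, as $\PP^2$ and
$\PP^1\times\PP^1$ show.

The next theorem says what remains of Li's result when the Moishezon
hypothesis is dropped altogether.

\begin{theorem}\label{thm:kappa}
\leavevmode
\begin{enumerate}
\item Every compact complex manifold $S$ of dimension $n$ with
$\kappa(S)\ge n-1$ is globally nondeformable.
\item For $n\ge3$ and $0\le k\le n-2$, there is a compact complex
$n$-fold of Kodaira dimension $k$ which is not globally nondeformable.
\end{enumerate}
\end{theorem}

Li's proof uses theorems of Rao and Koll\'ar to make the family locally
Moishezon, and then selects isomorphisms in a relative cycle space. Our
main task is to replace the first of these steps.
Theorem~\ref{thm:main}(1) will be deduced from the following statement,
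in which $S$ may be ruled.

\begin{theorem}\label{thm:product}
Let $\pi:\X\to\D$ be a smooth family with $X_t\simeq S$ for $t\ne0$,
where $S\in\FC$. After shrinking $\D$, the manifold $\X$ has a K\"ahler
modification. After a base change $t=s^N$, there is a bimeromorphic map
\[
F:\X\times_\D\D_s\dashrightarrow S\times\D_s
\]
over $\D_s$ that is biholomorphic over $\D_s^*$.
\end{theorem}

The proof uses the rational quotient $S\dashrightarrow R$ and has three
steps. First, the induced maps $X_t\dashrightarrow R$ have bounded
energy. As $R$ is not uniruled, their limits are again fibrations
(Proposition~\ref{prop:compact}), and this gives $X_0\in\FC$
(Proposition~\ref{prop:central}). Second, the maps need not converge as
$t\to0$, so we correct them by bimeromorphic self-maps of $R$. The
corrected maps form one meromorphic map $\X\dashrightarrow R$
(Proposition~\ref{prop:extension}). Third, a line bundle that is big
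along its fibers yields the K\"ahler modification, and Li's cycle-space
argument produces $F$. Proposition~\ref{prop:criterion} then passes from
$F$ to a holomorphic trivialization.

The energy bound rests on a mass estimate of Rao, Li and Liu--Shen; see
\cite[\S1.2]{LS2}. It was combined with a compactness theorem for
holomorphic maps \cite[Proposition~3.3]{LS1} in the study of limits of
K\"ahler manifolds with $c_1=0$ \cite{LiC,LS2}. The examples for
Theorem~\ref{thm:kappa}(2) adapt the quotient construction in Engel's
account \cite[\S2]{En} of complex structures on $S^6$.

\subsection*{Notation and conventions}
Manifolds are connected, and $\PP(E)$ parametrizes lines. The class
$\FC$ consists of the manifolds bimeromorphic to compact K\"ahler
manifolds. They carry K\"ahler currents and satisfy the
$\partial\bar\partial$-lemma. A \emph{fibration} is a dominant
meromorphic map of compact manifolds whose resolutions have connected
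fibers. We put $dd^c=\frac i\pi\partial\bar\partial$. For a meromorphic
map $h$ and a K\"ahler form $\omega$, the closed positive current
$h^*\omega$ has $L^1$ coefficients. It is therefore dominated by every
positive current that agrees with it on a dense Zariski open set.

\section{Current and fibration preliminaries}

\subsection{Masses and extension}

Given a smooth family, fix Gauduchon metrics $\gamma_t$ on $X_t$
depending smoothly on $t$; thus $dd^c\gamma_t^{n-1}=0$. The mass of a
positive $(1,1)$-current $T$ on $X_t$ is
$\|T\|=\int T\wedge\gamma_t^{n-1}$. The next lemma is a special case of
\cite[Lemma~1.3]{LS2}. We recall the argument, which is due to Rao and
Li.

\begin{lemma}\label{lem:mass}
Suppose that $X_t\simeq S\in\FC$ for $t\ne0$. Let $c\in H^2(\X,\R)$, and
for each $t\ne0$ let $T_t$ be a closed positive $(1,1)$-current in the
class $c|_{X_t}$. Then $\|T_t\|$ is bounded as $t\to0$.
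\end{lemma}

\begin{proof}
Represent $c$ by a closed real form $\theta$. The family is locally
trivial over $\Ds$ by Fischer--Grauert \cite{FG}, and the section of the
coherent sheaf $R^2\pi_*\OO_\X$ defined by $\theta^{0,2}$ vanishes
there. Hence $t^m\theta^{0,2}=\bar\partial\beta$ for some $m\ge0$ and
some smooth $(0,1)$-form $\beta$ on $\X$. For $t\neq0$, the form
$\theta-2\operatorname{Re}d(t^{-m}\beta)$ has type $(1,1)$, and on $X_t$
it differs from $T_t$ by a $dd^c$-exact current. The Gauduchon condition
gives
\[
\|T_t\|=a(t)+\operatorname{Re}\bigl(t^{-m}b(t)\bigr)
\]
with $a,b$ smooth on $\D$. Expanding $b$ in $t$ and $\bar t$, we get
\[
\|T_t\|=\sum_{l=1}^m|t|^{-l}p_l(\arg t)+O(1).
\]
Each trigonometric polynomial $p_l$ has mean zero, because
$t^{j-m}\bar t^{\,k}$ has nonzero frequency when $j+k<m$. If some $p_l$
were nonzero, the one with largest $l$ would take a negative value. This
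contradicts $\|T_t\|\ge0$.
\end{proof}

\begin{theorem}[{\cite[Theorem~1]{Siu75}}]\label{thm:siu}
Let $A$ be a proper analytic subset of a complex manifold $M$, and let
$U\subset M$ be an open set meeting every divisorial component of $A$.
Every meromorphic map from $(M\setminus A)\cup U$ to a compact K\"ahler
manifold extends meromorphically to $M$.
\end{theorem}

\subsection{Rational quotients and K\"ahler models}

A manifold $S\in\FC$ has a \emph{rational quotient}
$r:S\dashrightarrow R$; see \cite{Cam,GHS}. This is an almost
holomorphic fibration with rationally connected general fibers onto a
compact K\"ahler manifold that is not uniruled. It is unique up to
bimeromorphic maps of the base, and $R$ may be a point. The following
fact is also known; compare \cite{CH}.

\begin{lemma}\label{lem:L}
Some line bundle $L$ on $S$ is big on the general fiber of $r$.
\end{lemma}

\begin{proof}
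Take a K\"ahler modification $\mu:Y\to S$ such that $\rho=r\mu$ is
holomorphic, and let $m$ be the relative dimension of $\rho$. Its
general fibers have no nonzero holomorphic forms of positive degree, so
every holomorphic two-form on $Y$ comes from $R$. A rational class close
to a K\"ahler class can therefore be written as $\xi=\eta+\rho^*\beta$,
with $\eta$ K\"ahler and $\beta\in H^2(R,\R)$. Put
$v=\rho_*(\xi^m)\in\mathbb Q_{>0}$. The projection formula gives
\[
(m+1)v\,\xi-\rho^*\rho_*(\xi^{m+1})
=(m+1)v\,\eta-\rho^*\rho_*(\eta^{m+1}).
\]
This class is rational, of type $(1,1)$, and K\"ahler on smooth fibers.
A positive multiple of it is $c_1(L')$ for a line bundle $L'$. Set
$L=(\mu_*L')^{**}$. On a general fiber of $r$, the bundles $L$ and $L'$
agree outside a set of codimension at least two. By Hartogs' theorem,
$L$ is big on that fiber.
\end{proof}

\begin{lemma}\label{lem:kahler}
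Let $\phi:M\to B$ be a proper surjective holomorphic map of manifolds
with connected fibers, where $B$ is K\"ahler. Suppose that a line bundle
$L$ on $M$ is big on almost every fiber. Then $\phi^{-1}(B')$ has a
K\"ahler modification for every relatively compact domain $B'\subset B$.
\end{lemma}

\begin{proof}
Base change holds for all the sheaves $\phi_*L^k$ outside a countable
union of proper analytic subsets of $B$. Choose a smooth fiber outside
this set on which $L$ is big. For suitable $k$, the relative meromorphic
map defined by $\phi_*L^k$ is an immersion at some point of this fiber.
It is thus generically finite onto its image. By Stein factorization,
$M$ is bimeromorphic over $B$ to a space projective over $B$. Hironaka's
Chow lemma \cite{Hi} and resolution give, over a neighborhood of
$\overline{B'}$, a smooth modification of $M$ that is projective over
the base. It is K\"ahler over $B'$.
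\end{proof}

\section{From a meromorphic product to a holomorphic one}

The following variant of \cite[Proposition~3.1]{Li} uses the
exceptional-divisor argument of Matsusaka--Mumford \cite{MM} and Fujiki
\cite{Fu81}. We also keep track of the multiplicity of the divisor.

\begin{proposition}\label{prop:criterion}
Let $\pi:\X\to\D$ be a smooth family, and let
$F:\X\dashrightarrow S\times\D$ be bimeromorphic over $\D$ and
biholomorphic over $\Ds$. If $S$ is not affinely ruled, then $\pi$ is
trivial near $0$.
\end{proposition}

\begin{proof}
After shrinking $\D$, resolve $F$ by a finite sequence $p:W\to\X$ of
blow-ups with smooth compact centers over $0$. Let $q=F\circ p$, and let
$D\subset W$ be the strict transform of $S\times\{0\}$ under $q$. Then
$D$ is bimeromorphic to $S$, and $t$ vanishes to order one along $D$.

Suppose that $D$ is $p$-exceptional. It is then the strict transform of
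$\PP(N_{Z/W'})$, where $W'$ is an intermediate blow-up and $Z\subset W'$
is a connected center of codimension at least two. The order of $t$
along $D$ equals its multiplicity at a general point of $Z$. Hence
\[
dt:N_{Z/W'}\longrightarrow\OO_Z
\]
is nonzero. On a smooth modification of $Z$ its image becomes
invertible, and after twisting we obtain a surjection onto the structure
sheaf. Thus $S$ is affinely ruled, contrary to the assumption.

So $D$ is the strict transform of $X_0$, and $F$ is a local
biholomorphism at a general point of $X_0$. The meromorphic vector field
$(dF)^{-1}(\partial/\partial t)$ has no polar divisor and is therefore
holomorphic. It lifts $\partial/\partial t$, so its flow trivializes
$\pi$ near the compact fiber $X_0$.
\end{proof}

\section{Taking limits of meromorphic maps}\label{sec:limits}

In this section $(R,\omega)$ is a non-uniruled compact K\"ahler manifold
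of dimension $d\ge1$. Let $R^\circ$ be the set of points lying on no
rational curve. The cycle space of $R$ has countably many components,
all compact. Hence $R\setminus R^\circ$ lies in a countable union of
proper analytic subsets.

\subsection{Compactness}

We use three standard facts about holomorphic maps from the unit disk to
$R$; see \cite[Chapter~4]{MS}.
\begin{itemize}
\item[(D1)] An isolated singularity of a map of finite area is removable.
\item[(D2)] There are $\varepsilon_0,C_0>0$ such that a map of area at
most $\varepsilon_0$ is $C_0$-Lipschitz on the disk of radius $1/2$.
\item[(D3)] Let the maps $u_j$ have bounded area, and let
$\zeta_j,\zeta_j'\to0$. If $u_j(\zeta_j)\to y\in R^\circ$, then
$u_j(\zeta_j')\to y$.
\end{itemize}
Statement (D3) follows from Gromov compactness, since a different
cluster value would be joined to $y$ by a chain of rational curves.

\begin{lemma}\label{lem:disks}
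Let $T$ be a closed positive $(1,1)$-current on $B(0,2\rho)\subset\C^n$
of Euclidean mass at most $\nu\rho^{2n-2}$. Let $A$ be a proper analytic
subset, and let $h:B(0,2\rho)\setminus A\to R$ be holomorphic with
$h^*\omega\le T$. Given distinct $x,x'\in B(0,\rho/10)\setminus A$,
there is a point $w\notin A\cup\{x,x'\}$ with $|w-x|<|x-x'|$ and the
following property. On each of the two linear disks of radius $\rho$
through $w$, centered at $x$ and at $x'$, the map $h$ extends
holomorphically with area at most $C_n\nu$.
\end{lemma}

\begin{proof}
The average area of $h$ on the linear disks of radius $\rho$ centered at
$x$ is
\[
\int_{B(x,\rho)\setminus A}h^*\omega\wedge(dd^c\log|z-x|)^{n-1}.
\]
By the Lelong--Jensen formula for $T$, it is at most a dimensional
constant times $\nu$. The same holds at $x'$. Choose $w$ uniformly in
$B(x,|x-x'|)$. The direction of $w-x$ is uniformly distributed. The
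direction of $w-x'$ has density at most $4^n$, because this ball lies in
$B(x',2|x-x'|)$. So the expected sum of the two areas is at most
$C_n\nu$. Both disks meet $A$ in discrete sets, and (D1) applies.
\end{proof}

Let $\pi$ be any smooth family, possibly a product. The \emph{energy} of
a meromorphic map $h:X_t\dashrightarrow R$ is $\En(h)=\|h^*\omega\|$.
Identify the fibers by a $C^\infty$ trivialization and put
\[
\delta(h,h')=\int_{X_0}\operatorname{dist}_R(h,h')\,\gamma_0^n.
\]
For meromorphic maps $h_j:X_{t_j}\dashrightarrow R$ with $t_j\to0$ and
$h:X_0\dashrightarrow R$, we write $h_j\to h$ if the energies are
bounded and $\delta(h_j,h)\to0$. Local statements are read in product
charts for $\pi$.

\begin{proposition}\label{prop:compact}
Let $t_j\to0$, and let $h_j:X_{t_j}\dashrightarrow R$ be meromorphic
maps of bounded energy.
\begin{enumerate}
\item A subsequence converges to a meromorphic map
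$h:X_0\dashrightarrow R$.
\item Suppose that $h_j\to h$. Let $(x,y)\in X_0\times R^\circ$ be a
cluster point of the graphs of the $h_j$, for instance a point of the
graph of $h$. Then $h$ and all $h_j$ with $j$ large are holomorphic on a
fixed neighborhood of $x$. The convergence is uniform there, and
$h(x)=y$.
\item If $h_j\to h$ and the $h_j$ are fibrations, so is $h$. For almost
every $y\in R$, the fibers $h_j^{-1}(y)$ converge smoothly to the
compact submanifold $h^{-1}(y)$, and the maps are holomorphic near these
fibers for large $j$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) After passing to a subsequence, $h_j^*\omega$ converges weakly to a
closed positive current $T$ on $X_0$. For a small $\varepsilon_1>0$
depending only on $n$ and $\varepsilon_0$, let $Z$ be the set where the
Lelong number of $T$ is at least $\varepsilon_1$. It is a proper
analytic subset \cite{Siu74}. Near a point outside $Z$,
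Lemma~\ref{lem:disks} applies to $h_j$ with $C_n\nu\le\varepsilon_0$,
for a fixed radius and all large $j$. By (D2), the $h_j$ are uniformly
Lipschitz there, and in particular holomorphic. A subsequence converges
locally uniformly on $X_0\setminus Z$ to a holomorphic map $h$ with
$h^*\omega=T$.

Subtract from $T$ the integration currents on the divisorial components
of $Z$, weighted by the generic Lelong numbers. The result is closed and
positive, and has Lelong number zero at some point of each such
component \cite{Siu74}. Near that point, Lemma~\ref{lem:disks} with
$A=Z$ shows that $h$ is Lipschitz, so $h$ extends holomorphically.
Theorem~\ref{thm:siu} extends $h$ meromorphically to $X_0$.

(2) Suppose that $(x_j,y_j)$ and $(x_j',y_j')$ lie on the graph of
$h_j$. We claim that, along any subsequence,
\begin{equation}\label{eq:equi}
x_j\to x,\quad x_j'\to x,\quad y_j\to y
\quad\Longrightarrow\quad y_j'\to y.
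\end{equation}
By a small perturbation, we may take $x_j$ and $x_j'$ to be distinct
points where $h_j$ is holomorphic. Lemma~\ref{lem:disks} gives two disks
of fixed radius and bounded area that meet at a point $w_j\to x$. By
(D3) on the first disk, $h_j(w_j)\to y$. By (D3) on the second,
$y_j'\to y$.

Since $\delta(h_j,h)\to0$, each point of the graph of $h$ is a limit of
points of the graphs of the $h_j$ along the whole sequence. Applying
\eqref{eq:equi} along a subsequence, we see that $(x,y)$ is the only
point of the graph of $h$ over $x$. We can then apply \eqref{eq:equi}
along the whole sequence. It shows that a fixed neighborhood of $x$ is
sent into a coordinate ball about $y$ for all large $j$. Riemann's
extension theorem and Montel's theorem give (2).

(3) Each $y\in R^\circ$ is a value of every $h_j$, hence of $h$ by (2).
So $h$ is dominant. For such $y$, the compact fiber $h^{-1}(y)$ lies in
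the open set of locally uniform convergence, and the fibers
$h_j^{-1}(y)$ accumulate only on $h^{-1}(y)$. If $y$ is also a regular
value, the implicit function theorem gives smooth convergence of the
fibers. As $h_j^{-1}(y)$ is connected, so is $h^{-1}(y)$. Thus $h$ is a
fibration.
\end{proof}

In particular, a convergent sequence of fibrations converges locally
uniformly on an open set of full measure.

\subsection{Bimeromorphic self-maps}

We apply these notions to the group $\Bim(R)$, using the product family
with fiber $R$ and the metric $\omega$.

\begin{lemma}\label{lem:energy}
Let $g\in\Bim(R)$.
\begin{enumerate}
\item There is a constant $A$, depending only on $(R,\omega)$, such that
$\En(gh)\le A\En(g)\En(h)$ for every fibration $h:X_t\dashrightarrow R$.
\item A bound on $\En(g)$ gives bounds on $\En(g^{-1})$ and on the
volume of the graph of $g$.
\item Fix a fibration $h:M\dashrightarrow R$ with $M\in\FC$. A bound on
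the class of $(gh)^*\omega$ in $H^2(M,\R)$ gives a bound on $\En(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The mass of $g^*\omega$ controls its class. So
$g^*\omega=\theta+dd^c\varphi$, where $\varphi$ is
quasi-plurisubharmonic and $\theta$ is smooth with
$\theta\le A\En(g)\omega$. The current $h^*\theta+dd^c(\varphi\circ h)$,
defined through a resolution of $h$, is positive. It agrees generically
with $(gh)^*\omega$ and hence dominates it. Now pair with
$\gamma_t^{n-1}$.

(2) The positive numbers
$m_k=\int_{\Gamma_g}\mathrm{pr}_1^*\omega^{d-k}\wedge
\mathrm{pr}_2^*\omega^k$ form a log-concave sequence, by the
Khovanskii--Teissier inequalities on a K\"ahler resolution of the graph
$\Gamma_g$. Here $m_0$ is fixed and $m_1=\En(g)$. So all $m_k$ are
bounded, including $m_{d-1}=\En(g^{-1})$.

(3) Let $p:M'\to M$ be a modification with a K\"ahler form $\eta$ such
that $h'=hp$ is holomorphic. Let $v>0$ be the integral of
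$\eta^{\dim M-d}$ over a general fiber of $h'$. Since
$(gh')^*\omega\le p^*((gh)^*\omega)$, Fubini's theorem gives
\[
v\En(g)\le\int_{M'}p^*\bigl((gh)^*\omega\bigr)\wedge
h'^*\omega^{d-1}\wedge\eta^{\dim M-d}.
\]
The right side is a linear function of the class of $(gh)^*\omega$.
\end{proof}

By part (1) and Proposition~\ref{prop:compact}(2), composition is
continuous: if $g_j\to g$ in $\Bim(R)$ and $h_j\to h$ are fibrations,
then $g_jh_j\to gh$.

The next lemma gives a chart for $\Bim(R)$ at the identity. It is a
local K\"ahler substitute for Hanamura's structure theory \cite{Ha} in
the projective case. By a \emph{meromorphic family} of maps we mean a
meromorphic map on the total space that is holomorphic at a general
point of every fiber.

\begin{lemma}\label{lem:chart}
There are a ball $N\subset\C^e$ about $0$, with $e\ge0$, a meromorphic
family $(g_u)_{u\in N}$ in $\Bim(R)$ of bounded energy with $g_0=\id$,
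and a point $y_0\in R^\circ$, with the following properties.
\begin{enumerate}
\item The map $(u,y)\mapsto g_u(y)$ is holomorphic near $(0,y_0)$, and
$u\mapsto g_u(y_0)$ is an immersion at $0$.
\item A sequence in $\Bim(R)$ converges to $\id$ if and only if it is
eventually of the form $g_{u_j}$ with $u_j\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the Barlet space of $d$-cycles of $R\times R$, the homology class is
locally constant, and the cycles of volume at most a given number form a
compact set \cite{BM,Fu78}. Call a compact irreducible analytic subset
$C$ \emph{admissible} if it contains the graph of a bimeromorphic map.
Such graphs then form a dense Zariski open subset $C^\circ$ of $C$,
namely the set of reduced irreducible cycles.

Each cycle $c\in C$ has a unique component dominating the first factor,
and it is the graph of a meromorphic map $a_c$. The energy of $a_c$ is
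bounded on $C$. If $c_j\to c$, the graph of any subsequential limit of
the $a_{c_j}$ lies in the support of $c$. Thus $a_{c_j}\to a_c$ by
Proposition~\ref{prop:compact}(1). Taking $c_j\in C^\circ$ and using
Proposition~\ref{prop:compact}(3), we see that $a_c$ is bimeromorphic.
Hence $G(C)=\{a_c:c\in C\}$ is a compact subset of $\Bim(R)$.

Consider the meromorphic map $\Psi(c,x)=a_c(x)$ on $C\times R$. We claim
that its differential in $c$ is generically injective. If not, choose a
general $(c,x)$ with $y=\Psi(c,x)\in R^\circ$. The closure of the fiber
of $\Psi(\cdot,x)$ through $c$ contains a compact irreducible analytic
set $D\ni c$ of positive dimension. Let $D'$ be a resolution of $D$. The
graph of the induced map $D'\times R\dashrightarrow R$ contains
$D'\times\{x\}\times\{y\}$. By Proposition~\ref{prop:compact}(2) for a
constant sequence, this map is holomorphic near $D'\times\{x\}$. For
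$x'$ near $x$, it sends the compact manifold $D'\times\{x'\}$ into a
coordinate ball, hence to a point. So all members of $D\cap C^\circ$ are
graphs of the same map, a contradiction. The claim follows, and in
particular $\dim C\le d$.

Now fix an admissible $C$ of maximal dimension $e$, and let $C'$ be any
admissible set with $\id\in G(C')$. We show that
\begin{equation}\label{eq:absorb}
G(C)\,a=G(C)\qquad\text{for all }a\in G(C').
\end{equation}
The maps $a_ca_{c'}$ depend meromorphically on $(c,c')$. By flattening,
their graphs define a meromorphic map from $C\times C'$ to the cycle
space, whose image $C''$ is admissible. For general $c'$, the restriction
$C\times\{c'\}\dashrightarrow C''$ is generically injective. It is
dominant because $\dim C''\le e$. By compactness, $G(C)a_{c'}=G(C'')$
for general $c'$, and by continuity of composition this holds for every
$c'\in C'$. Taking $a_{c'}=\id$ gives $G(C'')=G(C)$, and
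\eqref{eq:absorb} follows.

Choose a general pair $(c_0,y_0)$ with $y_0\in R^\circ$. Then $c_0$ is a
smooth point of $C^\circ$, the map $\Psi$ is holomorphic and immersive
in $c$ at $(c_0,y_0)$, and $a_{c_0}$ is a local biholomorphism at $y_0$.
Let $N\subset C^\circ$ be a coordinate ball centered at $c_0$, and put
$g_u=a_{c_0}^{-1}a_u$. This gives (1) and the ``if'' part of (2).

Conversely, let $b_j\to\id$. It suffices to argue along subsequences. By
Lemma~\ref{lem:energy}(2), we may assume that the graphs lie in one
admissible $C'$, and then $\id\in G(C')$. By \eqref{eq:absorb},
$a_{c_0}b_j=a_{c_j}$ with $c_j\in C$. Any cluster point $c$ of $(c_j)$
satisfies $a_c=a_{c_0}$. So $c$ contains the irreducible cycle $c_0$ and
has the same volume, whence $c=c_0$. Thus $c_j\to c_0$ and
$b_j=g_{c_j}$ for large $j$.
\end{proof}

\section{Constructing a K\"ahler model of the family}

Throughout this section, $X_t\simeq S\in\FC$ for $t\ne0$. Let
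$r:S\dashrightarrow R$ be the rational quotient, let $\omega$ be a
K\"ahler form on $R$, and let $L$ be given by Lemma~\ref{lem:L}. When
$R$ is a point, the statements about maps to $R$ are trivial and their
fibers are the $X_t$ themselves.

The family is a holomorphic fiber bundle over $\Ds$ \cite{FG}.
Transporting one isomorphism along paths, choose isomorphisms
$f_t:X_t\to S$ for $t\ne0$ that all induce the same map
\[
H^2(S,\mathbb Z)\longrightarrow H^2(X_t,\mathbb Z)=H^2(\X,\mathbb Z).
\]
No continuity in $t$ is required. Put $h_t=r\circ f_t$. The currents
$h_t^*\omega$ represent a fixed class $c\in H^2(\X,\R)$, so the $h_t$
have bounded energy near $0$ by Lemma~\ref{lem:mass}. Using
Proposition~\ref{prop:compact}, fix $t_j\to0$ such that $h_{t_j}$
converges to a fibration $h_0:X_0\dashrightarrow R$.

\subsection{The central fiber}

\begin{proposition}\label{prop:central}
The manifold $X_0$ lies in $\FC$. Every limit of the maps $h_t$ along a
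sequence tending to $0$ has the form $gh_0$ with $g\in\Bim(R)$.
\end{proposition}

\begin{proof}
Give $L$ a smooth Hermitian metric. Since $S$ carries a K\"ahler
current, the curvature is a difference $T^+-T^-$ of closed positive
currents. By Lemma~\ref{lem:mass}, the currents $f_{t_j}^*T^\pm$ have
bounded mass. Cover $X_0$ by finitely many product charts whose fibers
are balls $B_\alpha$. After shrinking the balls, these currents have
plurisubharmonic potentials $\varphi^\pm_{\alpha,j}$ that are bounded in
$L^1(B_\alpha)$. Choose holomorphic frames $e_{\alpha,j}$ of
$L_j=f_{t_j}^*L$ with
\[
-\log|e_{\alpha,j}|=\varphi^+_{\alpha,j}-\varphi^-_{\alpha,j}
\quad\text{almost everywhere}.
\]
The logarithms of the moduli of the transition functions are
pluriharmonic and bounded in $L^1$. Hence the transition functions and
their inverses are locally uniformly bounded. Along a subsequence they
converge to the transition functions of a line bundle $L_0$ on $X_0$.

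For almost every $y\in R$, the fibers $P_j=h_{t_j}^{-1}(y)$ converge
smoothly to $P=h_0^{-1}(y)$. Each pair $(P_j,L_j)$ is isomorphic to
$(r^{-1}(y),L)$. With a partition of unity, give the $L_j$ new metrics
that converge smoothly to a metric on $L_0$. By the mean value
inequality and Montel's theorem, $L^2$-orthonormal bases of
$H^0(P_j,L_j^k)$ subconverge to an orthonormal system in $H^0(P,L_0^k)$.
Therefore
\[
h^0(P,L_0^k)\ge h^0\bigl(r^{-1}(y),L^k\bigr)\qquad(k>0),
\]
and $L_0$ is big on $P$. Lemma~\ref{lem:kahler}, applied to a resolution
of $h_0$, gives $X_0\in\FC$.

Let $h_0'$ be another limit, and let $T'$ be a weak cluster value of the
corresponding currents $h_t^*\omega$. Then $T'$ is closed and positive,
lies in $c|_{X_0}$, and equals $h_0'^*\omega$ on an open set $W$ of full
measure on which $h_0'$ is holomorphic. Almost every $P$ meets $W$, so
$T'|_P$ is defined by restricting local potentials. Its class is zero,
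because $P$ is isotopic to $P_j$ in $\X$ and $c|_{P_j}=0$. An exact
positive $(1,1)$-current on the Moishezon manifold $P$ vanishes. Hence
$dh_0'$ vanishes generically on $\ker dh_0$, and the image of
$(h_0,h_0')$ in $R\times R$ has dimension $\dim R$. Both maps are
fibrations, so this image has degree one over each factor. It is the
graph of the required $g$.
\end{proof}

\subsection{Extension of the rational quotient}

For $t\ne0$, put $\mathcal H_t=\{gh_t:g\in\Bim(R)\}$. This is the set of
all rational quotient maps $X_t\dashrightarrow R$, so it does not depend
on $f_t$.

\begin{proposition}\label{prop:extension}
After shrinking $\D$, there is a meromorphic map $H:\X\dashrightarrow R$
such that $H|_{X_t}\in\mathcal H_t$ for all $t\ne0$.
\end{proposition}

\begin{proof}
We may assume that $\dim R\ge1$. Take $(g_u)$ and $y_0$ from
Lemma~\ref{lem:chart}. By Proposition~\ref{prop:compact}(2), there is a
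point $x_0\in X_0$ at which $h_0$ is holomorphic and $h_0(x_0)=y_0$. Let
$\sigma$ be a local holomorphic section of $\pi$ through $x_0$.

Choose a holomorphic map $\lambda$ from a neighborhood of $y_0$ to
$\C^e$ such that $\lambda(y_0)=0$ and $u\mapsto\lambda(g_u(y_0))$ is a
local biholomorphism at $0$. For $y$ in a small open neighborhood $V$ of
$y_0$, the equation
\begin{equation}\label{eq:slice}
\lambda(g_u(y))=0
\end{equation}
has a unique small solution $u=u(y)$. It is holomorphic in $y$ and
vanishes when $\lambda(y)=0$. Call $k\in\mathcal H_t$ \emph{normalized}
if it is holomorphic at $\sigma(t)$ and
$k(\sigma(t))\in V\cap\{\lambda=0\}$.

\smallskip
\emph{Step 1: there are normalized $k_t\in\mathcal H_t$ with
$k_t\to h_0$ as $t\to0$.}
By Proposition~\ref{prop:central}, every limit of the $h_t$ has the form
$gh_0$. These limits have uniformly bounded energy by Fatou's lemma.
Since $X_0\in\FC$, Lemma~\ref{lem:energy}(3) and (2) give a uniform
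bound $\En(g^{-1})\le M_0$. Thus every sequence of parameters tending to
$0$ has a subsequence along which $g^{-1}h_t\to h_0$ for some such $g$.
It follows that
\[
\inf\{\delta(gh_t,h_0):\En(g)\le M_0\}\longrightarrow0\qquad(t\to0).
\]
So we can choose $k_t\in\mathcal H_t$ with $k_t\to h_0$. By
Proposition~\ref{prop:compact}(2), $k_t$ is holomorphic at $\sigma(t)$
for small $t$, and $k_t(\sigma(t))\to y_0$. Replace $k_t$ by
$g_{u(k_t(\sigma(t)))}\,k_t$. These maps are normalized for small $t$
and still converge to $h_0$.

\smallskip
\emph{Step 2: for every $M$ there is $\varepsilon>0$ such that, for
$0<|t|<\varepsilon$, at most one normalized $k\in\mathcal H_t$ satisfies
$\En(k)\le M$ and $\delta(k,h_0)<\varepsilon$.}
If $k=gh_t$ has energy at most $M$, the class of $k^*\omega$ in
$H^2(\X,\R)$ is bounded. By the choice of the $f_t$, the class of
$(gr)^*\omega$ on $S$ is then bounded independently of $t$. So $\En(g)$
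is bounded, by Lemma~\ref{lem:energy}(3).

Suppose that the assertion fails. There are then parameters $s_j\to0$
and distinct normalized maps $l_j$ and $b_jl_j$ in $\mathcal H_{s_j}$,
with $b_j\in\Bim(R)$, both converging to $h_0$. By the preceding
paragraph and Lemma~\ref{lem:energy}(1),(2), the $b_j$ have bounded
energy. Each subsequential limit $b$ satisfies $bh_0=h_0$, so
$b_j\to\id$. Lemma~\ref{lem:chart} gives $b_j=g_{u_j}$ with $u_j\to0$.
The points $y_j=l_j(\sigma(s_j))$ tend to $y_0$, and both $0$ and $u_j$
solve \eqref{eq:slice} for $y=y_j$. Hence $u_j=0$ for large $j$, a
contradiction.

\smallskip
\emph{Step 3: the $k_t$ form a meromorphic family over a small punctured
disk.}
Let $M_1$ and $M_2$ bound the energies of the $k_t$ and of the $g_u$,
respectively. Apply Step 2 with $M=M_1+2AM_1M_2$, and shrink $\D$ so
that $|t|<\varepsilon$ and $\delta(k_t,h_0)<\varepsilon/2$ on $\Ds$. Fix
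$t_*\in\Ds$ and a local holomorphic trivialization
$\psi_t:X_t\to X_{t_*}$ with $\psi_{t_*}=\id$. For $t$ near $t_*$, put
\[
k_t'=k_{t_*}\circ\psi_t,\qquad
k_t''=g_{u(k_t'(\sigma(t)))}\circ k_t'.
\]
Then $(k_t'')$ is a meromorphic family of normalized elements of the
$\mathcal H_t$, and $k_{t_*}''=k_{t_*}$. For $t$ close to $t_*$ we have
$\En(k_t')\le2M_1$, hence $\En(k_t'')\le M$. Dominated convergence gives
$\delta(k_t'',h_0)<\varepsilon$. By Step 2, $k_t''=k_t$ near $t_*$.

\smallskip
The $k_t$ thus define a meromorphic map $H$ on $\X\setminus X_0$. Since
$k_t\to h_0$ and $y_0\in R^\circ$, Proposition~\ref{prop:compact}(2)
gives a neighborhood $U$ of $x_0$ in $\X$ such that $H(U\setminus X_0)$
lies in a coordinate ball. So $H$ extends holomorphically to $U$. As
$X_0$ is irreducible, Theorem~\ref{thm:siu} extends $H$ to $\X$.
\end{proof}

\subsection{Selection of a meromorphic product}

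\begin{proof}[Proof of Theorem~\ref{thm:product}]
All fibers lie in $\FC$ by Proposition~\ref{prop:central}. By the Hodge
decomposition and semicontinuity their Hodge numbers are constant, so
$R^2\pi_*\OO_\X$ is locally free. The class
$c_1(f_t^*L)\in H^2(\X,\mathbb Z)$ defines a section of this sheaf that
vanishes on $\Ds$, hence on $\D$. It is therefore the first Chern class
of a line bundle $\mathcal L$ on $\X$. A topologically trivial line
bundle on a rationally connected manifold is trivial. Thus $\mathcal L$
is big on the general fiber of the rational quotient of $X_t$, for every
$t\ne0$.

Resolve the map $(H,\pi):\X\dashrightarrow R\times\D$ given by
Proposition~\ref{prop:extension}. The resulting proper map has connected
fibers, and the pullback of $\mathcal L$ is big on almost all of them.
By Lemma~\ref{lem:kahler}, $\X$ has a K\"ahler modification after
shrinking $\D$.

The rest follows \cite[Proposition~4.4]{Li}. The manifold $\X\times S$
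also has a K\"ahler modification. By Fujiki's theorem
\cite[Theorem~4.5 and Proposition~4.8]{Fu78}, after shrinking $\D$ again
every irreducible component of the relative cycle space of
$\X\times S\to\D$ is proper over $\D$. There are countably many
components. So one of them, $C$, contains the graph of $f_t$ for
uncountably many $t$, and it maps onto $\D$.

All cycles in $C$ are homologous, so they have degree one over both
$X_t$ and $S$. Those whose supports are finite over both factors form a
nonempty Zariski open subset $C^\circ$. They are graphs of isomorphisms,
because a finite bimeromorphic map onto a manifold is biholomorphic.
Choose a holomorphic arc $\D_s\to C$ whose center lies over $0$ and
whose other points lie in $C^\circ$ and over $\Ds$. In a suitable
coordinate, its projection to $\D$ is $t=s^N$. Over $\D_s^*$, the
support of the induced family of cycles is the graph of a biholomorphism
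onto $S\times\D_s^*$. The closure of this graph is a component of the
support over $\D_s$. It is thus analytic, and it defines $F$.
\end{proof}

\section{Constructing families that jump}

\subsection{Affinely ruled manifolds}

\begin{proposition}\label{prop:ruled}
An affinely ruled manifold of dimension at least two has a smooth
bimeromorphic model that is not globally nondeformable.
\end{proposition}

\begin{proof}
Let $\ell:E\to\OO_Z$ be as in the definition. The manifold
\[
\mathcal Y=\bigl\{([v:a],t)\in\PP(E\oplus\OO_Z)\times\C:\ell(v)=ta\bigr\}
\]
is a smooth family over $\C$, with fiber $\PP(E)$ over $1$. The group
$\C^*$ acts by $s\cdot([v:a],t)=([sv:a],st)$, and the action on the
central fiber $\PP(\ker\ell\oplus\OO_Z)$ is nontrivial. Each $v$ with
$\ell(v)=1$ gives an invariant section $t\mapsto([tv:1],t)$.

Choose finitely many distinct such vectors $v_i$ so that no nonzero
holomorphic vector field on $\PP(E)$ vanishes at all the points $[v_i]$.
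Blow up the corresponding sections one after another, taking strict
transforms. Each center is an invariant section of a smooth family, so
we obtain a smooth family with a $\C^*$-action. Its noncentral fibers
are isomorphic to the blow-up $S'$ of $\PP(E)$ at the $[v_i]$, and
$H^0(S',T_{S'})=0$. Its central fiber has a nontrivial $\C^*$-action, so
it is not isomorphic to $S'$.
\end{proof}

\subsection{Manifolds of nonnegative Kodaira dimension}

\begin{lemma}\label{lem:Q}
Let $B$ be a compact Riemann surface with a nonconstant map $\psi$ to an
elliptic curve $J$. There is a compact complex threefold $Q$ with a
$\C^*$-action and a surjective holomorphic map $p:Q\to B$ with connected
fibers, such that $K_Q\simeq p^*K_B$. In suitable local coordinates
$(a,b,z)$ centered at some point, $p=ab$ and the action is generated by
$a\partial_a-b\partial_b$.
\end{lemma}

\begin{proof}
On $Y=B\times J$, put $\tau(x,z)=(x,z+\psi(x))$. Take a line bundle of
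degree $m>0$ on $J$, with a metric of translation-invariant curvature.
Let $A$ be its pullback to $Y$, and put $M=\tau^*A\otimes A^{-1}$. By
the theorem of the square, $\tau^*M\otimes M^{-1}$ is trivial on each
curve $\{x\}\times J$, and its metric is flat there. Hence there is an
isometry
\begin{equation}\label{eq:lift}
\tau^*M\simeq M\otimes N,
\end{equation}
where $N$ is a Hermitian line bundle on $B$, pulled back to $Y$.
Restricting to $B\times\{0\}$ gives $\deg N=2m\deg\psi$. For $m$ large,
choose a section $s$ of $N$ with simple zeros and $|s|<1$.

For $i\in\mathbb Z$, consider the smooth threefold
\[
U_i=\bigl\{(a_i,b_i)\in(M\otimes N^{-i})\oplus(M^{-1}\otimes N^{i+1}):
a_ib_i=s\bigr\}.
\]
Glue $\{b_i\ne0\}\subset U_i$ to $\{a_{i+1}\ne0\}\subset U_{i+1}$ by
$a_{i+1}=b_i^{-1}$ and $b_{i+1}=sb_i$, and call the result $U$. Over
$\{s\ne0\}$ it is the complement of the zero section of $M$. Locally
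over $\{s=0\}\subset Y$, it is the product of a disk with the usual
surface covering the Tate curve, whose central fiber is an infinite
chain of rational curves. In particular $U$ is a manifold.

The isometry \eqref{eq:lift} lifts $\tau$ to an automorphism $\phi$ of
$U$ with $\phi(U_i)=U_{i+1}$. The compact sets
$D_i=\{|a_i|\le1,\ |b_i|\le1\}$ are given over $\{s\ne0\}$ by
$|s|^{i+1}\le|a_0|\le|s|^i$. They form a locally finite cover of $U$,
and $\phi(D_i)=D_{i+1}$. So $\mathbb Z$ acts properly, hence freely, and
$Q=U/\langle\phi\rangle$ is a compact manifold with connected fibers
over $B$. The action
$\zeta\cdot(a_i,b_i)=(\zeta a_i,\zeta^{-1}b_i)$ of $\C^*$ descends to
$Q$.

Let $x$ be a local coordinate on $B$. The form
$(da_i/a_i)\wedge dx\wedge dz$ does not depend on $i$ or on the local
frames, and it is $\phi$-invariant. Near a zero of $s$, take frames with
$s=x$. Then $(a_i,b_i,z)$ are coordinates, $x=a_ib_i$, and the form is
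$da_i\wedge db_i\wedge dz$. So the form has neither zeros nor poles.
This proves $K_Q\simeq p^*K_B$ and gives the stated coordinates.
\end{proof}

\begin{proposition}\label{prop:nonfujiki}
For $n\ge3$ and $0\le k\le n-2$, there is a smooth family of $n$-folds
with $X_t\simeq S$ for $t\ne0$, $\kappa(S)=k$, and $X_0\not\simeq S$.
\end{proposition}

\begin{proof}
Put $M=Q\times B_1\times\dots\times B_{n-3}$. Choose exactly $k$ of the
curves $B,B_1,\dots,B_{n-3}$ of genus at least two, and the others
elliptic. Then $\kappa(M)=k$. Let $q(t)\in M$ have coordinates
$(a,b,z)=(t,0,0)$ in $Q$ and be constant in the other factors. Let $\X$
be the blow-up of $M\times\D$ along the graph of $q$. The points $q(t)$
with $t\ne0$ lie in one $\C^*$-orbit. So the noncentral fibers are
mutually isomorphic, and they have Kodaira dimension $k$.

Let $W_t\subset T_{M,q(t)}$ be the space of values of global holomorphic
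vector fields. Then
\[
h^0(X_t,T_{X_t})=h^0(M,T_M)-\dim W_t.
\]
By Blanchard's lemma, $\Aut^0(M)$ acts compatibly on $B$. It therefore
preserves the critical locus of $M\to B$, which is $\{a=b=0\}$ near
$q(0)$. Thus $\partial_a\notin W_0$, whereas $\partial_a\in W_t$ for
$t\ne0$. Global fields whose values form a basis of $W_0$ remain
independent of each other and of $\partial_a$ near $q(0)$. Hence
$\dim W_t>\dim W_0$ for small $t\ne0$, and $X_0\not\simeq X_t$.
\end{proof}

\section{Proofs of the nondeformability theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (2) is Proposition~\ref{prop:ruled}. For (1), suppose first that
$X_t\simeq S$ for all $t\ne0$. The base change in
Theorem~\ref{thm:product} is a smooth family with central fiber $X_0$.
It is trivial near $0$ by Proposition~\ref{prop:criterion}, so
$X_0\simeq S$.

Now suppose only that uncountably many fibers are isomorphic to $S$.
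Some irreducible component of the relative cycle space of
$\X\times S\to\D$ contains graphs of isomorphisms over uncountably many
points. As in the proof of Theorem~\ref{thm:product}, its general member
is such a graph. Its map to $\D$ is nonconstant and so has a local
section through a general point. Hence $\pi$ is trivial with fiber $S$
over some open set.

The Kodaira--Spencer class is a section of the coherent sheaf
$R^1\pi_*T_{\X/\D}$ and vanishes on that open set. Its support $\Sigma$
is therefore discrete. Over the connected set $\D\setminus\Sigma$ the
family is locally trivial, with fiber $S$. By the first paragraph, the
fibers over $\Sigma$ are also isomorphic to $S$. So $\pi$ is locally
trivial everywhere \cite{FG}, and the Kodaira--Spencer class vanishes.
Since $\D$ is Stein, $\partial/\partial t$ has a global holomorphic
lift. Integrating it along radii gives $\X\simeq S\times\D$.
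\end{proof}

\begin{lemma}\label{lem:aut}
Let $X$ be a compact complex manifold of dimension $n$ with
$\kappa(X)\ge n-1$. Then $\Aut^0(X)$ is trivial or an elliptic curve.
\end{lemma}

\begin{proof}
Let $v\ne0$ be a holomorphic vector field, with flow $\Phi_\tau$. The
flow preserves the function $\int_X|\cdot|^{2/m}$ on $H^0(X,K_X^m)$, so
it acts trivially on this space by Liouville's theorem. Thus $v$ is
tangent to the fibers of all pluricanonical maps, and $\kappa(X)=n-1$.

Take an Iitaka fibration $X'\to B$, with $X'$ a smooth modification of
$X$ and $B$ a projective manifold \cite[\S6]{Ue}. A general fiber is an
elliptic curve and is the normalization of its image in $X$. The flow
lifts to this curve, so $v$ is a nonzero translation field on it. Over a
dense Zariski open subset of $B$, the periods of the flow therefore form
a lattice $\mathbb Z\omega_1+\mathbb Z\omega_2$, with locally
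holomorphic generators and $\operatorname{Im}(\omega_2/\omega_1)>0$.

In finitely many charts covering $X$, Gronwall's inequality gives
\[
|\Phi_\tau(x)-x-\tau v(x)|\le C|\tau|^2|v(x)|
\]
for small $\tau$. So the nonzero periods are uniformly bounded away from
$0$, and so is the covolume of the lattice. Minus the logarithm of the
covolume is
\[
-\log|\omega_1|^2-\log\operatorname{Im}(\omega_2/\omega_1).
\]
This function is plurisubharmonic and bounded above. It extends to $B$
and is constant. Since $-\log\operatorname{Im}$ is strictly subharmonic,
$\omega_2/\omega_1$ is locally constant, and then so is $\omega_1$.

The flow thus factors through an elliptic curve acting on $X$. Near a
fixed point, the compact orbits would lie in a coordinate ball and be
points, which is impossible as $v\ne0$. So $v$ vanishes nowhere. Every
other vector field is tangent to the same curves. It is a holomorphic
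multiple of $v$, hence a constant multiple.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kappa}]
Part (2) is Proposition~\ref{prop:nonfujiki}. For (1), let $X_t\simeq S$
for $t\ne0$. Semicontinuity of plurigenera gives $\kappa(X_0)\ge n-1$.
By Lemma~\ref{lem:aut}, $\Aut^0(X_0)$ is a compact complex torus,
possibly trivial. Rao--Wang \cite[Theorem~1.6]{RW} prove that, in any
smooth family whose central fiber has this property,
$h^0(X_t,T_{X_t})$ is constant near $0$. By Grauert's base change
theorem, every holomorphic vector field on $X_0$ then extends to a
vertical field near $X_0$.

The Kodaira--Spencer class vanishes on $\Ds$, so it is killed by a power
of $t$. Let $k\ge0$ be minimal such that $t^k\partial/\partial t$ has a
holomorphic lift $V$ near $X_0$. If $k\ge1$, then $V$ is tangent to
$X_0$, and $V|_{X_0}$ extends to a vertical field $V'$. The holomorphic
field $(V-V')/t$ lifts $t^{k-1}\partial/\partial t$, which contradicts
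minimality. Hence $k=0$, and the flow of $V$ gives $X_0\simeq S$.
\end{proof}

\end{document}
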